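# Equipartition of Random Knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider knots given by a random petal diagram, a random grid diagram, or a polygon with $n$ independent random vertices. With probability exponentially close to 1, the resulting knot type has probability $n^{-dn+o(n)}$, where $d=1,2,3$ respectively. In particular, even the most probable knot type is exponentially unlikely. The proof recovers the random data from an incompressible sphere with few punctures and then counts such spheres.

## Introduction

### Random Knots and Local Knots

Frisch and Wasserman [FW] and Delbrück [De] conjectured that a long random closed curve is knotted with high probability. This was proved for lattice polygons by Sumners and Whittington [SW] and by Pippenger [P], and for Gaussian polygons by Diao, Pippenger and Sumners [DPS]. These proofs find a small knotted summand. Such summands are not expected when a single step is as long as the diameter of the curve. See Even-Zohar's survey [E].

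### Three Models

There are three standard models with long steps. Each builds a knot $K_n$ from independent, identically distributed *steps* $\omega_1,\dots,\omega_n\in\mathbb R^d$, with indices read modulo $n$.

- **Petal diagrams** ($d=1$, $n$ odd), also called the Petaluma model [A+, EHLN]. The step $z_i$ is uniform in $(0,1)$. Put $u_i=(-1)^i(\cos\frac{\pi i}n,\sin\frac{\pi i}n)$. The knot consists of the horizontal *chords* from $(-u_i,z_i)$ to $(u_i,z_i)$, with the end of each chord joined to the beginning of the next by a segment.
- **Grid diagrams** ($d=2$). The step $(x_i,y_i)$ is uniform in $(0,1)^2$. A row runs from $(x_i,y_i)$ to $(x_{i+1},y_i)$, and a column runs from there to $(x_{i+1},y_{i+1})$. We put rows at level $z=-1$ and columns at level $z=1$, and join them at the corners by *upright* segments, that is, segments parallel to the $z$-axis.
- **Polygons** ($d=3$). The steps are the vertices. Their density is bounded, continuous and positive on an open convex set $\Omega$, and zero elsewhere. This includes Millett's uniform random polygons in a cube [M].

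Let $p_n(K)$ be the probability that $K_n$ has knot type $K$.

### Earlier Work

Even-Zohar, Hass, Linial and Nowik [EHLN] asked how many knots appear in the petal model, and with what probabilities. Using the Casson invariant, they proved $p_{2m+1}(K)\le 8m^{-1/10}$ for every $K$. They also recorded that the Frisch–Wasserman–Delbrück conjecture was open for grids and polygons. We know of no better published bound on $\max_Kp_n(K)$.

Lower bounds on the number of types that occur are given in [EHLN] and, superexponentially for grids, by Malyutin and Stupakov [MS]. Such counts do not tell how the probability is distributed among the types.

### Results

Call events *exponentially likely* if their probability is at least $1-e^{-cn}$ for some $c>0$ and all large $n$.

**Theorem A (Equipartition).** *In each of the three models, for every $\delta>0$ it is exponentially likely that*
$$n^{-(d+\delta)n}\le p_n(K_n)\le n^{-(d-\delta)n}.$$

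**Corollary B.** *In each of the three models:*

1. *There is $c>0$ such that $\max_Kp_n(K)\le e^{-cn}$ for all large $n$.*
2. *The Shannon entropy of the knot type of $K_n$ is $(d+o(1))\,n\log n$.*
3. *For every $\delta>0$, it is exponentially likely that the petal number, arc index or stick number of $K_n$, respectively, exceeds $(1-\delta)n$.*

The bound in (1) is uniform, so $K$ may depend on $n$ and be as complicated as $K_n$ itself. Equivalently, two independent samples are isotopic with exponentially small probability. Our constants $c$ are not explicit, and we do not determine the exact order of $\max_Kp_n(K)$.

### Tables of Spheres

A plane that cuts off a fraction $\varepsilon$ of the steps divides $K_n$ into about $2\varepsilon n$ arcs. We make a table showing which arcs are entangled with which, and prove three facts.

- The plane can be compressed to an incompressible sphere without changing most of the table (Section 3).
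- The table determines most steps up to an error $n^{-1+\varepsilon}$ (Section 4).
- A given knot type admits only $n^{O(\varepsilon n)}$ tables (Section 2).

The first fact is proved in the spirit of Kesten's pattern theorem [K] and of the Peierls argument. The third rests on the following theorem, which continues the surface counts of Masters [Ma] and of Kahn and Markovic [KM].

**Theorem (Lackenby–Tsvietkova [LT]).** *There are absolute constants $c_1,c_2$ such that, for $m\geq1$, an orientable hyperbolic 3-manifold of finite volume $V$, closed or cusped, contains at most $(c_1V)^{c_2m}$ isotopy classes of connected, orientable, properly embedded essential surfaces with $\chi\ge-m$.*

## 1. Geometric Preliminaries on Arcs in a Ball

### 1.1. Essential Paths

Let $b$ be a proper arc in a 3-ball $B$. A path in $B\setminus b$ with ends on $\partial B$ is *$b$-essential* if it is not homotopic in $B\setminus b$, with ends fixed, to a path in $\partial B\setminus b$.

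Two other proper arcs $a,a'$ are *$b$-separated* if every path that runs along $a$, then in $\partial B\setminus b$, and then along $a'$ is $b$-essential. Both arcs may be traversed in either direction.

**1.1.A. Localization.** *Let a ball $Q\subset\operatorname{Int}B$ meet $b$ in one arc, and meet a path $\alpha$ as above in one subarc $e$. If $e$ is $(b\cap Q)$-essential in $Q$, then $\alpha$ is $b$-essential. The converse holds if both $b\subset B$ and $b\cap Q\subset Q$ are knotted as a trefoil.*

*Proof.* Put $X=B\setminus(b\cup\operatorname{Int}Q)$. The group $\pi_1(B\setminus b)$ is the amalgam of $\pi_1X$ and $\pi_1(Q\setminus b)$ over $\pi_1(\partial Q\setminus b)=\mathbb Z$. If $\alpha$ is inessential, then $e$ is homotopic into $X$. The factors of an amalgam embed in it and intersect in the amalgamated subgroup. Hence $e$ is inessential in $Q$.

Under the last assumption, untying $b\cap Q$ unknots $b$, so $\pi_1X$ is generated by a meridian on $\partial B$. If $e$ is inessential, then $\alpha$ is homotopic into $X$, and therefore into $\partial B\setminus b$. ∎

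### 1.2. The Grid Lock

Draw a $5\times5$ grid diagram of the trefoil inside a square $R$. Delete its leftmost column, and move one of the two loose corners slightly along its row. Put the rows at level $-\frac14$ and the four remaining columns at level $\frac14$. Join them by upright segments, and draw upright segments from the loose corners up to level $\frac12$.

The result is a trefoil-knotted arc $b$ in $Q=R\times[-\frac12,\frac12]$, which we call the *grid lock*. The coordinate lines through its corners divide $R$ into cells. Only the order of these lines matters. A cell is *essential* if the upright segments crossing $Q$ over it are $b$-essential.

**1.2.A. Essential Cells.** *Some cell is essential. The cells adjacent to $\partial R$ are not.*

*Proof.* As in the Dehn presentation, $\pi_1(Q\setminus b)$ is generated by loops made of upright segments and of paths in the top and bottom faces. If no cell were essential, this group would be a quotient of $\pi_1(\partial Q\setminus b)=\mathbb Z$. A segment over an outer cell slides into a side face. ∎

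So in each of the two coordinate directions there are two adjacent cells of which exactly one is essential. Their common side lies on the projection of an edge of $b$, which we call a *threshold edge*.

### 1.3. The Petal Lock

The petal diagram projects onto the boundaries of $n$ triangles that meet only at the origin. Suppose five consecutive heights lie inside a closed interval $J$, in the relative order $(1,3,5,2,4)$.

Let $\Sigma$ be the union of a small disc $\Sigma_0$ about the origin with much thinner neighborhoods of the four triangles between these five chords. The ball $Q=\Sigma\times J$ cuts an arc $b$ out of this part of the knot. We call it the *petal lock*. Its closure is the five-petal knot $(1,3,5,2,4)$, which is a trefoil [A+].

Any other chord with height in $J$ crosses $Q$ in a diameter of $\Sigma_0$. Its direction lies outside the double wedge spanned by the five chords. Reparametrizing angles and heights shows that whether this diameter is $b$-essential depends only on which of the six *gaps* of $J$ contains its height.

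**1.3.A. Essential Gaps.** *Some gap is essential. The two outer gaps are not.*

*Proof.* The ball $Q$ is obtained from $\Sigma_0\times J$ by attaching four balls along rectangles. Each contains one unknotted subarc of $b$ with both ends in the rectangle. So $\pi_1((\Sigma_0\times J)\setminus b)$ maps onto $\pi_1(Q\setminus b)$.

Let $\Pi$ be the product of $J$ with a diameter in a direction outside the wedge. Then $(\Sigma_0\times J)\setminus b$ deformation retracts onto $\Pi\setminus b$. The group of the latter is generated by loops made of horizontal diameters and of pieces of $\partial\Pi\subset\partial Q$. Conclude as in 1.2.A. ∎

### 1.4. Why Companions Do Not Matter

**1.4.A. Lemma.** *Let a connected 3-manifold $X\subset S^3$ be the union of $X_0$ and disjoint exteriors $E_1,\dots,E_r\subset\operatorname{Int}X$ of nontrivial knots, glued along tori $T_i$. Then the kernel of $\pi_1X_0\to\pi_1X$ depends only on $(X_0,T_1,\dots,T_r)$.*

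*Proof.* Let $X_I$ be $X_0$ with the tori $T_i$, $i\in I$, coned off. Start with $I=\varnothing$. As long as some $T_i$ with $i\notin I$ is not $\pi_1$-injective in $X_I$, add $i$ to $I$. This process depends only on $X_0$ and its tori.

We claim, by induction, that $\pi_1E_i$ has trivial image in $\pi_1X$ for all $i\in I$. By the induction hypothesis, $\pi_1X_0\to\pi_1X$ factors through $\pi_1X_I$. So the next torus $T_i$ is not $\pi_1$-injective in $X$, and it has a compressing disc. This disc lies in the solid torus $S^3\setminus\operatorname{Int}E_i$. Its boundary is therefore a meridian, which normally generates $\pi_1E_i$. This proves the claim.

When the process stops, $\pi_1X$ is obtained from $\pi_1X_I$ by amalgamating the remaining knot groups along injective tori. Thus $\pi_1X_I$ embeds in $\pi_1X$, and the kernel is that of $\pi_1X_0\to\pi_1X_I$. ∎

## 2. Incompressible Spheres and Their Tables

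### 2.1. Tables

A sphere $S$ transverse to a knot $K\subset S^3$ meets it in *punctures* and cuts it into *arcs*, each lying in one of two balls. The sphere is *incompressible* if neither ball contains a proper disc that misses $K$ and has arcs on both of its sides.

Number the arcs consecutively along $K$. The *table* of $S$ records, for every ordered pair $(a,b)$ of distinct arcs in the same ball, whether $a$ is $b$-essential. All other arcs are ignored in this test.

### 2.2. A Knot Has Few Tables

**2.2.A. Counting Theorem.** *There is an absolute constant $C_0$ with the following property. If $K$ has a diagram with at most $n^2$ crossings and $N\le n$, then the incompressible spheres with at least $4$ and at most $N$ punctures have at most $n^{C_0N}$ different tables.*

*Proof.* Let $M$ be the exterior of $K$. For such a sphere $S$, put $F=S\cap M$. This surface is incompressible and is not an annulus, so it is essential, and $K$ is nontrivial.

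*The pieces of $M$.* We use the JSJ decomposition of a knot exterior [JS, B]. Its pieces form a tree. Each is hyperbolic, a torus knot exterior, a cable space, or a composing space $P\times S^1$ with $P$ planar. No two composing spaces are adjacent. Each JSJ torus bounds a knotted solid torus containing $K$. The Seifert fibers are meridians on the boundary of a composing space, and are not meridians on the boundaries of the other Seifert pieces.

The manifold $M$ has a triangulation with $O(n^2)$ tetrahedra. By Kneser–Haken finiteness it has $O(n^2)$ pieces. By the simplicial volume bound, each hyperbolic piece has volume $O(n^2)$.

*The pieces of $F$.* Isotope $F$ to meet the JSJ tori minimally. The curves of intersection are essential, and so is $F_v=F\cap M_v$ in each piece $M_v$. Each curve lies on a sphere, so it is unknotted. An unknotted essential curve on the boundary of a knotted solid torus is a meridian.

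Hence $F_v$ consists of vertical annuli in a composing space, and is horizontal in the other Seifert pieces. Outside the composing spaces, all components have $\chi<0$. A planar surface with $\chi<0$ has at most $3|\chi|$ boundary circles, so there are at most $3N$ curves of intersection. If $F_v$ has $m_v$ boundary circles, then $|\chi(F_v)|\le m_v$ and $\sum m_v\le7N$.

*The data.* Record which pieces $F$ meets, and the numbers $m_v$. This gives $n^{O(N)}$ possibilities. For each such piece, make one further record, with $n^{O(m_v)}$ possibilities.

- If $M_v$ is hyperbolic, record the isotopy class of $F_v$. It is determined by the classes of its components, which are counted by [LT].
- If $M_v$ is a cable space or a torus knot exterior, again record the isotopy class of $F_v$. This surface consists of parallel fibers of a fibration over the circle. It is determined by its homology class, and hence by the homology class of its boundary. The latter is given by at most two integers of size at most $m_v$.
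- If $M_v=P\times S^1$, write $F_v=\Gamma\times S^1$ for a system of arcs $\Gamma$. Consider the boundary circles of $P$ missed by $\Gamma$. From each region of $P\setminus\Gamma$ containing such circles, remove one disc with holes that contains all of them. Call the remainder $P'$. Record $(P',\Gamma)$ up to orientation-preserving homeomorphisms that preserve each boundary circle met by $\Gamma$. This amounts to a graph in the sphere with $m_v/2$ edges, labelled vertices and some marked faces.

In the last case, the boundary torus of $M_v$ nearest to $K$ is met by $F$, because $F$ is connected. So the torus over each new circle of $P'$ bounds a nontrivial knot exterior disjoint from $S\cup K$. Let $M_0$ be $M$ with all these exteriors removed.

Fix a model for each recorded class, and identify each $F_v$ with its model. On every torus met by $F$, record also the resulting bijection between the model curves of the two sides. This gives another factor $n^{O(N)}$.

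*Equal data give equal tables.* Suppose $S$ and $S'$ have the same data. We obtain homeomorphisms between corresponding pieces of $M_0$ and $M_0'$ that carry $F$ to $F'$. On each torus to be glued, they are homotopic to the identity, and the two sides send each curve of $F$ to the same curve of $F'$.

After adjustment in collars, they glue to a homeomorphism $(M_0,F)\to(M_0',F')$. It preserves the meridians of $K$. So it extends over a neighborhood of $K$, taking $(S,K)$ to $(S',K)$.

Apply 1.4.A to $X=B\setminus b$, for each arc $b$ and the ball $B$ containing it. It shows that the homeomorphism preserves the relation "$a$ is $b$-essential". Thus the tables agree, up to at most $2N$ choices of numbering. ∎

### 2.3. Reducible Intervals

Let $S$ be any sphere transverse to $K$. Suppose some arcs are declared *weak*, and some pairs of arcs on the same side are declared *close*.

An *interval* is a proper subarc of $K$ made of consecutive arcs. Recursively, an interval is *reducible* if it has the form
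$$a_0I_1a_1\cdots I_ra_r,\tag{1}$$
where the $a_j$ are arcs, the $I_j$ are reducible intervals, and one of the following holds:

- $r=0$ and $a_0$ is weak;
- $r=1$ and $a_0,a_1$ are close;
- $r\ge2$.

An arc is *adjacent* to an interval if it shares an end with it and is not contained in it. An arc is *free* if it is adjacent to no reducible interval. It is *spoiled* if it is contained in a reducible interval or adjacent to one.

An arc $g$ *controls* its side of $S$ if the other arcs on that side have two properties:

- every arc that is not weak is $g$-essential;
- every two arcs that are not close are $g$-separated.

**2.3.A. Controlled Compression.** *Suppose each side of $S$ is controlled by a free arc. Then there is an incompressible sphere $S'$, whose punctures are among those of $S$, such that every unspoiled arc is an arc of $S'$. The tables of $S$ and $S'$ agree on the unspoiled arcs.*

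*Proof.* We compress repeatedly, maintaining the following properties. Here $g$ denotes the controlling arc of the side in question.

1. Every current arc has the form (1) with all $I_j$ reducible. The two controlling arcs and all unspoiled arcs are current arcs.
2. Among the original arcs that are still current, the relations "essential" and "separated" are unchanged.
3. A current arc $a_0I_1a_1$ with $a_0,a_1$ not close is $g$-essential.

A compressing disc $E$ cuts one of the two balls in two. Let $W$ be the part not containing $g$, and let $\Delta$ be the disc in which $W$ meets the current sphere. Replace $\Delta$ by $E$, so that $W$ passes to the other side.

Every current arc in $W$ is homotopic in $W$ into $\Delta$, so it is not $g$-essential. By (1)–(3), it is a reducible interval. The punctures that disappear are the ends of these intervals. None of them is an end of a controlling arc or of an unspoiled arc. The new arcs on the other side are old arcs joined by reducible intervals. This proves (1).

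Let $b$ be an arc common to the two spheres, lying in the old ball $B$ and the new ball $B'$. There is a homotopy equivalence $B'\setminus b\to B\setminus b$ that is a homeomorphism on the boundary and fixes the other common arcs. On the side that loses $W$, it is a homeomorphism pushing $E$ across $W$ to $\Delta$. On the side that gains $W$, it is the retraction collapsing $W$ to $\Delta$. This proves (2), and also (3) for the old arcs.

The retraction sends a new arc $a_0I_1a_1$ to a path made of $a_0$, a path in $\Delta$, and $a_1$. If $a_0,a_1$ are not close, they are $g$-separated, so this path is $g$-essential. This proves (3) for the new arcs.

Each compression removes punctures, so the process stops. ∎

## 3. An Incompressible Sphere for a Random Knot

### 3.1. Runs and Arcs

Fix $0<\varepsilon<1/20$. From now on, constants other than $C_0$ may depend on $\varepsilon$ and on the model.

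The *height* of a step is its last coordinate. Let $S$ be the plane of constant height, together with $\infty$, below which a step falls with probability $\varepsilon$. It is exponentially likely that the number $N$ of arcs of $K_n$ satisfies
$$\varepsilon n\le N\le3\varepsilon n.\tag{2}$$

A *run* is a maximal string of consecutive steps on one side of $S$. Let $(w_j)_{j\in\mathbb Z}$ be independent runs, upper for even $j$ and lower for odd $j$. We can sample $\omega_1,\omega_2,\dots$ by concatenating them, starting from $w_0$ with probability $1-\varepsilon$ and from $w_1$ otherwise.

The runs $w_{j-1},w_j,w_{j+1}$ determine the arc $a_j$ through $w_j$. In the petal model, $a_j$ just means the list of heights $w_j$. Number the arcs of $K_n$ so that $a_2,\dots,a_{N-2}$ are among them. We declare the three remaining *seam* arcs to be weak, and close to every arc on their side.

### 3.2. Guards

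A single arc can control a whole side if it carries enough locks.

**3.2.A. Existence of Guards.** *For every $h>0$, one can define weak arcs, close pairs and* guards *on each side so that:*

1. *$\mathbb P(a_j\text{ is weak})\le h$, and $\mathbb P(a_i,a_j\text{ are close})\le h$ for $|i-j|\ge4$.*
2. *Any guard among the non-seam arcs of $K_n$ controls its side.*
3. *An event of probability greater than $1-\varepsilon$ that is determined by the arcs other than $a_j$ meets the event "$a_j$ is a guard" with positive probability.*

*Proof.* In each model, (2) follows from 1.1.A: the path to be tested will cross the ball of one lock exactly once, and essentially.

*Petal diagrams.* Cover almost all heights on the given side by finitely many short, disjoint, closed intervals $J$. In each, choose an interior subinterval, its *core*, that fills almost all of $J$. A guard is a run consisting of one petal lock for each $J$, with an essential gap containing the core.

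An arc is weak unless its first height lies in a core whose interval contains no other height of the arc. A pair is close unless the first height of one of its arcs lies in a core whose interval contains no other height of either arc.

Heights are almost surely distinct, so (1) holds when the intervals are short enough and the cores cover enough. Guards have positive probability and runs are independent, which gives (3).

*Grid diagrams.* Make the same definitions with corners in place of heights and squares in place of intervals. Keep the squares out of a thin strip along $S$. A guard is an arc whose corners in each square are consecutive and form a grid lock, with an essential cell containing the core.

To apply 1.1.A, move the rows and the four columns of the relevant lock to the levels $\mp\frac14$. This isotopy meets no other part of the knot.

The other arcs determine only the first and last columns of $a_j$. Whatever these are, a guard can be formed by placing one row in the strip at the beginning, one between consecutive locks, and one at the end. This is an open condition, so (3) holds.

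*Polygons.* Choose a compact set $D\subset\Omega\cap S$ and a number $\rho>0$. With probability as near to 1 as we wish, an arc has these properties:

- its ends lie in $D$, at distance greater than $\rho$;
- its end edges make angles greater than $\rho$ with $S$.

We may also arrange that the four ends of two independent arcs are pairwise more than $\rho$ apart, with probability as near to 1 as we wish.

Choose a disc, the *hole*, in an essential cell of the grid lock. Take finitely many copies of the lock, of horizontal diameter less than $\rho/2$ and with projections in $\Omega\cap S$, such that the concentric halves of their holes cover $D$.

Next choose $\eta>0$ so small that an arc is very unlikely to have a vertex within $2\eta$ of $S$. Require also that an end edge as above drifts by less than half the radius of a hole while within $2\eta$ of $S$. Flatten the copies into disjoint layers of $\Omega$, at distances between $\eta$ and $2\eta$ from $S$.

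A guard is an arc that meets each of these boxes exactly in a small perturbation of its lock. An arc is weak if it fails one of the two listed properties or has a vertex within $2\eta$ of $S$. A pair is close if one of its arcs is weak or two of its ends are within $\rho$. Then (1) holds.

If an arc is not weak, its first edge passes through a hole, and the rest of the arc misses that box. If a pair is not close, the other arc misses the box too. This gives (2).

With probability at least $\varepsilon$, the run $w_j$ has two or more vertices. Condition on this and on the other arcs. The first and last vertices of $w_j$ then lie on prescribed rays starting from $S$, with positive densities along these rays near $S$. Every length at least 2 has positive probability, and the interior vertices have positive densities.

Choose the first and last vertices within $\eta$ of $S$, and join them by a polygonal path through all the locks. This is possible because the complement of the boxes in the given half of $\Omega$ is connected. The condition is open, and (3) follows. ∎

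### 3.3. Reducible Intervals Are Rare

**3.3.A. Existence of the Sphere.** *For every $0<\gamma<1/4$ there is $h>0$ for which the following is exponentially likely. Both sides of $S$ have a free guard, and at most $3\gamma N\le\gamma n$ arcs are spoiled.*

We first estimate the probability of a family of intervals. Put $\theta=h^{1/54}$, and fix an even $N$ satisfying (2). Consider the cycle made of $a_2,\dots,a_{N-2}$ and three seam arcs.

**3.3.B. Lemma.** *The probability that this cycle contains disjoint reducible intervals, each of length at least $L$, of total length $m$ is at most*
$$h^{-1}\Bigl(4\theta\,(eNL/m)^{1/L}\Bigr)^m.\tag{3}$$
*In the sequence $(a_j)_{j\in\mathbb Z}$, a given interval of length $m$ is reducible with probability at most $(4\theta)^m$.*

*Proof.* Fix the recursive decompositions (1) of the intervals. They form a forest, and each arc occurs in exactly one node as its only, first, last or an intermediate arc. So the decompositions are determined by a word of length $m$ in four letters and by the set of initial arcs. There are at most $(eNL/m)^{m/L}$ choices of this set.

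Let $n_0$ and $n_1$ be the numbers of nodes with $r=0$ and $r=1$. Over the nodes with $r\ge2$ we have $\sum(r-1)\le n_0$, so these nodes contain at most $3n_0$ arcs. Hence $m\le4n_0+2n_1$.

Each node with $r\le1$ imposes a condition, weak or close, and different conditions involve different arcs. At most $n_0$ of the pairs enclose a single arc. After discarding these, at least $m/6$ conditions remain. In the cycle, discard at most four more: those involving a seam arc, and a pair forming the ends of an interval of length $N-1$.

Each remaining condition has probability at most $h$. Its indices are within distance 2 of those of at most eight other conditions. So at least a ninth of the conditions are mutually independent. Their number is at least $m/54-1$ in the cycle, and at least $m/54$ in the infinite sequence. ∎

*Proof of 3.3.A.* Take $\theta=\min(\gamma,\varepsilon)/100$. It suffices to treat each $N$ in (2) separately. We use the fact that any family of intervals has a disjoint subfamily covering at least a third of its union.

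For $L=1$ and $m\ge\gamma N/3$, the bound (3) is at most $h^{-1}2^{-m}$. So it is exponentially likely that reducible intervals cover at most $\gamma N$ arcs. Then at most $3\gamma N$ arcs are spoiled.

In the infinite sequence, $a_j$ fails to be free with probability at most $2\sum_{m\ge1}(4\theta)^m<\varepsilon$. Freeness is determined by the other arcs. By 3.2.A(3), there is $\beta>0$ such that $a_j$ is a free guard with probability at least $\beta$, on either side.

Fix a large $L$. Call a guard a *candidate* if it is adjacent to no reducible interval of length at most $L$. At positions spaced $2L+4$ apart and away from the seam, being a candidate gives independent events of probability at least $\beta$. So it is exponentially likely that each side has at least $\beta N/(8L)$ candidates.

For $m\ge2^{-L}N$, the bound (3) is again at most $h^{-1}2^{-m}$. So it is exponentially likely that reducible intervals longer than $L$ cover at most $3\cdot2^{-L}N$ arcs. They are then adjacent to at most $6\cdot2^{-L}N$ arcs. If $6\cdot2^{-L}<\beta/(8L)$, some candidate on each side is free. ∎

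## 4. Reading the Steps from the Table

### 4.1. Probes

A short arc carrying a single lock detects on which side of a threshold another arc passes. Put $k=1,2,4$ in the three models respectively. Let $e_1,\dots,e_k$ be the standard basis of $\mathbb R^k$.

**4.1.A. Local Coordinates.** *There are an integer $\ell$, cubes $U_1,\dots,U_s\subset\mathbb R^k$,* labels *$\lambda_i\in\{0,\dots,s\}$, and* marks *$\mu_i\in U_{\lambda_i}$ defined when $\lambda_i\ne0$, with the following properties.*

1. *The pair $(\lambda_i,\mu_i)$ is a fixed function of $\omega_{i-\ell},\dots,\omega_{i+\ell}$. We have $\mathbb P(\lambda_i=0)\le3\varepsilon$, and the mark has bounded density for each nonzero label.*
2. *If $\lambda_i\ne0$, then step $i$ lies on an upper arc determined by the same steps. For fixed nonzero labels $\lambda_{i-1},\lambda_i$, the step $\omega_i$ is a Lipschitz function of $(\mu_{i-1},\mu_i)$.*
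3. *For each $\lambda\ne0$ and $j\le k$, certain blocks of $\ell$ consecutive steps are designated as* $(\lambda,j)$-probes. *A probe contains an upper arc $b$ and has a smooth function $\varphi_b$ on $U_\lambda$ with $\|\nabla\varphi_b-e_j\|_1\le\frac13$. If $\lambda_i=\lambda$, then whether the arc through step $i$, assumed distinct from $b$, is $b$-essential determines the sign of $\varphi_b(\mu_i)$.*
4. *There is $c>0$ such that, for every segment in $U_\lambda$ of length $t$ parallel to $e_j$, a random block is a $(\lambda,j)$-probe whose function has a zero on this segment with probability at least $ct$.*

*Proof.* With probability at least $1-2\varepsilon$, steps $i$ and $i+1$ are both upper. We construct marks and probes on a small neighborhood of any generic configuration of their arc. Finitely many such neighborhoods carry all but $\varepsilon$ of this probability. The label is the number of the first neighborhood containing the configuration, or $0$ if there is none. Blocks are padded to a common length $\ell$.

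In each model, $b$ will be a trefoil-knotted arc containing a lock. So both directions of 1.1.A apply.

*Petal diagrams.* Put $\mu_i=z_i$. Choose an interval $J$ about $z_i$, above $S$, containing no other height of the arc. A probe consists of a lower step, a petal lock in $J$, and another lower step. Its closure along $S$ is the five-petal trefoil.

By 1.3.A, one height $\zeta$ of the lock separates an essential gap from an inessential one. Let $\zeta$ range over a small neighborhood of $z_i$, and keep the other four heights outside this neighborhood. Let $U_\lambda$ be a smaller interval about $z_i$, and put $\varphi_b(z)=z-\zeta$.

*Grid diagrams.* Put $\mu_i=(x_i,y_i)$. Choose a square about this corner, above $S$, containing no other corner of the arc. A probe is a grid lock in this square whose two loose corners are joined directly to lower rows. Its closure along $S$ is a stabilization of the trefoil diagram.

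For $j=1,2$, use a threshold edge transverse to $e_j$, and define $\varphi_b$ as in the petal case.

*Polygons.* Choose two interior points of the edge $\omega_i\omega_{i+1}$, and parallel planes through them transverse to the edge. The mark of a nearby edge consists of the four coordinates of its intersections with these planes.

For the $j$-th coordinate, place a small affine copy of the grid lock at the corresponding point, away from the other edges of the arc. Direct its upright segments along the given edge. Let a threshold edge lie in the plane, along the line on which the $j$-th coordinate has its given value. Then nearby edges cross the lock essentially or not according to the side on which they pass the threshold edge.

Complete the lock, without further knotting, to a polygonal path in $\Omega$ of which only the first and last vertices are lower. The probes are the small perturbations of this path.

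Let $\varphi_b$ be the determinant whose vanishing says that the marked line meets the line of the threshold edge. Normalize it so that for the unperturbed probe it is the $j$-th coordinate minus a constant. The gradient bound holds by continuity. Translating the probe in the $j$-th direction sweeps the zero set of $\varphi_b$ across a sufficiently small cube $U_\lambda$. The density of the vertices is locally bounded below, so (4) follows.

The mark is a submersive function of $(\omega_i,\omega_{i+1})$, so its density is bounded. Finally, $\omega_i$ is the intersection of two marked lines whose angle is bounded away from $0$ and $\pi$ on the neighborhood. This gives (2). ∎

### 4.2. Most Steps Are Pinned

Put $r=n^{-1+\varepsilon}$. Call the first $\lfloor\varepsilon n\rfloor$ steps *initial*, and divide them into blocks of length $\ell$.

Let $A$ be a set of these blocks. A point $\mu\in U_\lambda$ is *$A$-pinned* if $\|\mu'-\mu\|_\infty\le4r$ for every $\mu'\in U_\lambda$ at which all $(\lambda,j)$-probes in $A$ have the same signs as at $\mu$. Step $i$ is *$A$-pinned* if $\varepsilon n+\ell<i<n-\ell$, its label is nonzero, and its mark is $A$-pinned.

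**4.2.A. Pinning.** *For all sufficiently small $\gamma>0$, the following is exponentially likely. For every $A$ that omits at most $\gamma n$ blocks, all but $7\varepsilon n$ steps are $A$-pinned.*

*Proof.* First fix a set $A$ containing at least half of the blocks, and a small $\eta>0$.

Take a segment crossing $U_\lambda$ in the direction $e_j$, and divide it into pieces of lengths between $r/2$ and $r$. A piece is *cut* if it contains a zero of the function of some $(\lambda,j)$-probe in $A$. Each such function has at most one zero on the segment. So by 4.1.A(4), a block cuts some member of a given set of pieces with probability at least $c$ times their total length.

There are only $2^{O(1/r)}=e^{o(n)}$ sets of pieces. Hence it is exponentially likely that at most a fraction $\eta$ of the pieces are uncut. By Fubini's theorem and Markov's inequality, it is exponentially likely that this holds for all but a fraction $\eta$ of the segments, for all $\lambda$ and $j$.

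Then all points $\mu$ outside a set of measure $O(\eta+r)$ have the following property. For every $j$, there are zeros of $(\lambda,j)$-probes on both sides of $\mu$ in the direction $e_j$, within distance $2r$.

Such a point is pinned. Indeed, let $\|\mu'-\mu\|_\infty=t>4r$, with, say, $\mu'_j-\mu_j=t$. For the probe with a zero just beyond $\mu$,
$$-\tfrac83r\le\varphi_b(\mu)<0,\qquad \varphi_b(\mu')\ge\varphi_b(\mu)+\tfrac23t>0 .$$

Now condition on the initial steps. Marks have bounded density. So for small $\eta$, each step with $\varepsilon n+\ell<i<n-\ell$ is unpinned with probability at most $4\varepsilon$. These events are independent within each residue class modulo $2\ell+1$. By Hoeffding's inequality, it is exponentially likely that at most $7\varepsilon n$ steps in all are unpinned.

The exponential rate obtained depends neither on $A$ nor on $\gamma$. There are at most $(e/\gamma)^{\gamma n}$ sets $A$ to consider. For small $\gamma$, a union bound finishes the proof. ∎

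## 5. The Distribution of Knot Types

### 5.1. No Type Has Many Typical Presentations

**5.1.A. Theorem.** *For every $\delta>0$ there are exponentially likely events $G_n$ such that, for all large $n$ and every knot type $K$,*
$$\mathbb P(G_n\text{ holds and }K_n\text{ has type }K)\le n^{-(d-\delta)n}.$$

*Proof.* Fix $\varepsilon$, and then the labels and probes of 4.1.A. Next choose $\gamma\le\varepsilon/(2\ell+1)$ as in 4.2.A. Last, choose the guards as in 3.3.A. Let $G_n$ be the event that (2) and the conclusions of 3.3.A and 4.2.A hold.

On $G_n$, 2.3.A gives an incompressible sphere $S'$ with at least $N/4\ge4$ and at most $3\varepsilon n$ punctures. Let $A$ be the set of initial blocks that contain no spoiled arc. It omits at most $\gamma n$ blocks.

Attach to the configuration a *record* consisting of:

- the set of lower steps, and the labels;
- the spoiled arcs, the punctures of $S'$ as a subset of those of $S$, and the $A$-pinned steps;
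- the table of $S'$, numbered from the first puncture after step 1.

The first two items have $e^{O(n)}$ values. In each model, $K_n$ has a diagram with at most $n^2$ crossings. So by 2.2.A, the configurations of type $K$ have at most $e^{O(n)}n^{3C_0\varepsilon n}$ records.

Suppose $\omega$ and $\omega'$ have the same record and the same initial steps. Then they have the same probes in $A$. If step $i$ is pinned and lies on an unspoiled arc, the table determines the signs of these probes at its mark. Therefore $\|\mu_i-\mu_i'\|_\infty\le4r$.

At most $(2\ell+1)\gamma n\le\varepsilon n$ labelled steps lie on spoiled arcs, so this inequality holds for all but $8\varepsilon n$ steps. By 4.1.A(2), we get $|\omega_i-\omega_i'|=O(r)$ on a set of at least $(1-17\varepsilon)n$ non-initial steps. This set is determined by the record.

The steps are independent and have bounded density. Conditioning on the initial steps, we see that each record has probability at most $e^{O(n)}r^{d(1-17\varepsilon)n}$. The probability in the theorem is thus at most
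$$e^{O(n)}\,n^{\left(3C_0\varepsilon-d(1-\varepsilon)(1-17\varepsilon)\right)n}.$$
Since $C_0$ does not depend on $\varepsilon$, a small enough $\varepsilon$ gives the result. ∎

### 5.2. The Number of Types

**5.2.A. Lemma.** *Each model produces at most $e^{O(n)}n^{dn}$ knot types.*

*Proof.* There are $n!$ petal diagrams and at most $(n!)^2$ grid diagrams.

For polygons, consider the $O(n^2)$ cubic polynomials in $3n$ variables that express coplanarity of two nonadjacent edges. The knot type is constant on each component of the complement of their zero sets. By Warren's theorem [W], the complement of $m$ hypersurfaces of degree at most $D$ in $\mathbb R^q$, with $m\ge q$, has at most $(4eDm/q)^q$ components. ∎

### 5.3. Proof of Theorem A

By 5.2.A, the types with $p_n(K)<n^{-(d+\delta)n}$ have total probability at most $e^{O(n)}n^{-\delta n}$.

There are at most $n^{(d-\delta)n}$ types with $p_n(K)>n^{-(d-\delta)n}$. Apply 5.1.A with $\delta/2$. The total probability of these types is then at most $\mathbb P(G_n\text{ fails})+n^{-\delta n/2}$. ∎

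### 5.4. Proof of Corollary B

For (1), take $\delta=\frac12$. Either $p_n(K)\le n^{-n/2}$, or the event that $K_n$ has type $K$ lies in the exceptional event of Theorem A.

For (2), the entropy is the expectation of $-\log p_n(K_n)$. Theorem A gives the lower bound, and 5.2.A gives the upper bound.

For (3), by 5.2.A there are at most $e^{O(n)}n^{d(1-\delta)n}$ types with a presentation of size at most $(1-\delta)n$. Apply 5.1.A with $\delta/2$ to each of them, and sum. ∎
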